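\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\F{{\mathbb F}}
\def\e{\mathbf{e}}
\def\bA{\mathbf{A}}
\def\bG{\mathbf{G}}
\def\sC{\mathsf{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Correlations twisted by trace functions]
{Correlations of any order of multiplicative functions twisted by algebraic trace functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove analogues of the Chowla and Elliott conjectures, of every order and with ordinary averages, for correlations twisted by a trace function modulo a prime $p$. In particular,
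$$
\sum_{n\le N}\mu(n+h_1)\cdots\mu(n+h_k)\,\cK(n)=o(N)
$$
for every $k$ if $\cK(n)$ is a normalised Kloosterman sum and $p$ and $N/p^{1/2}$ tend to infinity. The M\"obius factors may be replaced by arbitrary $1$-bounded multiplicative functions, and $\cK$ by any isotypic trace function of bounded conductor outside an explicit family of rank one. For $k=2$ we save a power of $\log p$ and also treat generalised divisor functions. The case of a single M\"obius or divisor factor, in the range $N\ge p^{1/2+\eps}$, is due to M.~A.~Korolev and I.~E.~Shparlinski (2020).
\end{abstract}

\maketitle

\section{Background and motivation}

Let $p$ be a prime and put $\e(z)=\exp(2\pi iz)$. For $m\ge2$ the normalised Kloosterman sums
$$
\Kl_m(n;p)=p^{-(m-1)/2}\sum_{\substack{x_1,\ldots,x_m\in\F_p^*\\ x_1\cdots x_m=n}}
\e\left(\frac{x_1+\cdots+x_m}{p}\right)
$$
satisfy Deligne's inequality $|\Kl_m(n;p)|\le m$. One would like to know how they oscillate with $n$, and above all whether this oscillation is related to the multiplicative structure of the integers.

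The natural setting for this question is the class of {\it isotypic trace functions\/} of Fouvry, Kowalski and Michel~\cite{FKM1}. These are the Frobenius traces $\cK(n)$ of middle-extension sheaves $\cF$ on the affine line over $\F_p$ which are pure of weight zero and geometrically isotypic. The {\it conductor\/} of $\cF$ is the sum of its rank, its number of singularities and its Swan conductors, and it is an upper bound for $|\cK(n)|$. Examples are
\begin{itemize}
\item the sums $\Kl_m(n;p)$ and the symmetric powers of $\Kl_2(n;p)$;
\item normalised Frobenius traces in non-isotrivial families of elliptic curves;
\item the functions $\chi(\varphi(n))\e(\psi(n)/p)$, where $\chi$ is a multiplicative character and $\varphi$, $\psi$ are rational functions.
\end{itemize}

Suppose that $\cK(n)$ is not proportional to a function $\e(an/p)\chi(n)$. It is shown in~\cite{FKM1} that the sum of $\mu(n)\cK(n)$ over $n\le N$ admits a power saving for $N\ge p^{3/4+\eps}$. Korolev and Shparlinski~\cite{KS} reached the range
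\begin{equation}\label{eq:range}
N\ge p^{1/2+\eps}
\end{equation}
with the bound
\begin{equation}\label{eq:KS}
\sum_{n\le N}\mu(n)\cK(n)=O\left(N\frac{\log\log p}{\log p}\right),
\end{equation}
and obtained a similar result for the generalised divisor function $\tau_\nu(n)$. The exponent $1/2$ is the limit of the P\'olya--Vinogradov method even for sums of $\cK(n)$ with no weight.

The bound~\eqref{eq:KS} was motivated by Sarnak's program~\cite{Sar} on the randomness of the M\"obius function. Behind that program lie the conjectures of Chowla~\cite{Cho} and Elliott~\cite{Ell}, which concern the {\it joint\/} behaviour of multiplicative functions at neighbouring integers. Here we study trace functions at this level. We fix $k\ge2$ pairwise non-proportional linear forms
$$
L_i(n)=a_in+b_i,\qquad a_i\ge1,\quad b_i\ge0,\quad \gcd(a_i,b_i)=1,
$$
with integer coefficients, and for multiplicative functions $f_1,\ldots,f_k$ we consider the sum
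\begin{equation}\label{eq:C}
\sC_p(\cK,N)=\sum_{n\le N}f_1(L_1(n))\cdots f_k(L_k(n))\,\cK(n).
\end{equation}
The coefficient of $\cK(n)$ is no longer multiplicative, so neither the bilinear methods of~\cite{FKM1,KS} nor the criterion of K\'atai~\cite{Kat} and Bourgain, Sarnak and Ziegler~\cite{BSZ} applies to it.

Without the twist, Tao~\cite{Tao} proved the logarithmically averaged Chowla and Elliott conjectures for $k=2$, and Tao and Ter\"av\"ainen~\cite{TT} proved the logarithmically averaged Chowla conjecture for odd $k$. Following work of Helfgott and Radziwi{\l}{\l}~\cite{HR} and Pilatte~\cite{Pil}, the logarithmic averaging for $k=2$ has been removed in a recent preprint of OpenAI~\cite{OAI}. Explicit savings are given by Lichtman~\cite{Lic} and Hughes~\cite{Hug}, and Walsh~\cite{Wal} treats the product of two divisor functions. Each of these results either has two factors or uses logarithmic averages.

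As for twisted correlations, Frantzikinakis and Host~\cite{FH} showed that for every $k$ the twist by $\e(\alpha n)$, with a fixed irrational $\alpha$, has logarithmic mean zero. Frantzikinakis~\cite{Fra} treated twists by independent random signs. For the particular product $\tau_2(n)\tau_2(n+h)$, periodic twists are accessible by spectral methods, see Grimmelt and Merikoski~\cite{GM}.

We obtain cancellation in~\eqref{eq:C} for every $k$ and all $1$-bounded $f_1,\ldots,f_k$, with no logarithmic averaging, in a range slightly wider than~\eqref{eq:range}.

\section{Our approach and main results}

We multiply $n$ by integers $d$ from a dyadic interval, each of which has very many small prime factors, and collect the terms for which $dn$ is close to a given integer $x$. The numbers $dL_i(n)$ then fall into a very sparse set. As a result, the terms collected at $x$ involve far fewer values of the functions $f_i$ than there are terms. On the other hand, as $x$ varies, the corresponding values of $\cK$ behave like independent random variables. A high moment shows that, for most $x$, {\it no\/} choice of the few values of the $f_i$ can correlate with them.

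The use of dilations in correlation problems goes back to~\cite{Tao,HR,Pil}. Dilations with unusually many prime factors, and the restriction to integers with a prescribed number of small prime factors, appear in the weighted dilation graphs of OpenAI and in~\cite{Wal}; see the account in~\cite[Section~1.2]{Wal}. The sparseness we exploit is the phenomenon found by Erd\H{o}s~\cite{Erd}. The comparison of the number of multiplicative functions with the randomness of the weight is a local form of the argument used for random signs in~\cite{Fra}. Our treatment of products of trace functions builds on~\cite{FKM1,FKM2,Katz}. We use no result of the recent preprints quoted above.

As usual, $F\ll G$ and $F=O(G)$ mean that $|F|\le CG$ for a constant $C$. All constants may depend on $\eps$, on the forms $L_i$, on the parameters $\nu_i$ below and on the conductor of $\cF$, but not on $p$, $N$ or the functions $f_i$.

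We call $\cK$ {\it exceptional\/} for $L_1,\ldots,L_k$ if the geometrically irreducible constituent of $\cF$ has rank one, is at most tamely ramified at the zeros of the $L_i$, and is unramified at all other finite points. By Kummer and Artin--Schreier theory, for large $p$ such a function agrees, apart from $O(1)$ residues, with a constant multiple of
\begin{equation}\label{eq:exc}
\e(P(n)/p)\,\chi_1(L_1(n))\cdots\chi_k(L_k(n)),
\end{equation}
where $P$ is a polynomial of bounded degree and the $\chi_i$ are multiplicative characters. Thus every geometrically irreducible sheaf of rank at least two gives a non-exceptional function. For large $p$, so does $\e(\psi(n)/p)$ when $\psi$ has a finite pole, and so does $\chi(n^2+1)$ for non-principal $\chi$.

\begin{theorem}\label{thm:all}
Fix $k\ge2$ and $\eps>0$. Let $\cK$ be an isotypic trace function modulo $p$ of bounded conductor which is not exceptional for $L_1,\ldots,L_k$, and let $f_1,\ldots,f_k$ be multiplicative functions with $|f_i|\le1$. If $16\le U\le p^{1/2}$ and $N\ge Up^{1/2}$, then
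$$
\sC_p(\cK,N)\ll\frac{N}{(\log\log U)^{1-\eps}}.
$$
\end{theorem}

For example, for distinct integers $h_1,\ldots,h_k\ge0$ we have, in the range~\eqref{eq:range},
$$
\sum_{n\le N}\mu(n+h_1)\cdots\mu(n+h_k)\Kl_m(n;p)\ll\frac{N}{(\log\log p)^{1-\eps}}.
$$

For two factors we get a larger saving and can admit unbounded functions.

\begin{theorem}\label{thm:two}
Let $k=2$. Fix integers $\nu_1,\nu_2\ge1$ and a real $\eps>0$, and put $\nu=\min\{\nu_1,\nu_2\}$. Let $\cK$ be an isotypic trace function modulo $p$ of bounded conductor which is not exceptional for $L_1,L_2$, and let $f_1,f_2$ be multiplicative functions with $|f_i|\le\tau_{\nu_i}$. If $p^{1/2+\eps}\le N\le p^{1/\eps}$, then
$$
\sC_p(\cK,N)\ll N(\log p)^{\nu_1+\nu_2-2-\nu/2+\eps}.
$$
\end{theorem}

The trivial bound here is $O(N(\log p)^{\nu_1+\nu_2-2})$. In particular, the sum of $\mu(n)\mu(n+h)\cK(n)$ is $O(N(\log p)^{-1/2+\eps})$.

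Finally, write $\Kl_2(n;p)=2\cos\theta_p(n)$ with $\theta_p(n)\in[0,\pi]$, and let $\mu_{\rm ST}$ be the Sato--Tate measure $\frac2\pi\sin^2\theta\,d\theta$. Theorem~\ref{thm:all} shows that patterns of Kloosterman angles are independent of patterns of the M\"obius function, whatever the frequencies of the latter may be.

\begin{cor}\label{cor:ST}
Fix $k\ge2$, intervals $I_1,\ldots,I_k\subseteq[0,\pi]$ and values $\delta_1,\ldots,\delta_k\in\{-1,0,1\}$. For a multiplicative function $f$ with values in $\{-1,0,1\}$, let $\cA$ be the set of $n\le N$ with $f(n+i)=\delta_i$ for $i=1,\ldots,k$. If $p\to\infty$ and $N/p^{1/2}\to\infty$, then, uniformly in $f$,
$$
\#\{n\in\cA:\ \theta_p(n+i)\in I_i,\ i=1,\ldots,k\}
=\#\cA\prod_{i=1}^k\mu_{\rm ST}(I_i)+o(N).
$$
\end{cor}

Thus, if $\lambda$ is the Liouville function, the sequence $\lambda(n)\Kl_2(n;p)$ shows each of the $2^k$ sign patterns of length $k$ with asymptotic frequency $2^{-k}$.

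\section{Correlations of trace functions}

Let $\Pi$ be the absolute Galois group of the function field of the line over $\overline\F_p$. By a {\it representation\/} we mean a continuous finite-dimensional representation of $\Pi$ over the algebraically closed coefficient field of $\cF$, ramified at finitely many points. The representation attached to $\cF$ is a direct sum of copies of an irreducible representation $W$. We recall that tensor products of irreducible representations are semisimple.

For an affine map $\gamma(x)=\alpha x+\beta$ with $\alpha\ne0$, the pull-back $\gamma^*W$ is ramified at $\xi$ if and only if $W$ is ramified at $\gamma(\xi)$. We say that the slope $\alpha$ has {\it large order\/} if its multiplicative order exceeds a sufficiently large constant, depending on the conductors involved. We write $V^+=V$ and $V^-=V^\vee$ for a representation, and $z^+=z$ and $z^-=\overline z$ for a complex number.

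A representation is called {\it degenerate\/} if it has a one-dimensional subrepresentation which is unramified at all finite points. For a finite point $s$, let $\Pi_s$ be the closed normal subgroup generated by the inertia groups at $s$. A degenerate representation has nonzero $\Pi_s$-invariants for every $s$, whereas an irreducible representation ramified at $s$ has none.

\begin{lemma}\label{lem:Del}
Let $\gamma_1,\ldots,\gamma_m$ be affine maps over $\F_p$, and choose signs such that $\bigotimes_{i}\gamma_i^*W^\pm$ is not degenerate. Let $1\le U\le p^{1/2}$ and $X\ge Up^{1/2}$. Then, for any arithmetic progression $\cC$ with at most $X$ terms and with difference prime to $p$,
$$
\left|\sum_{x\in\cC}\prod_{i=1}^m\cK(\gamma_i(x))^\pm\right|\le C^mXU^{-2/3},
$$
where $C$ depends only on the conductor of $\cF$.
\end{lemma}

\begin{proof}
Call the summand $\phi(x)$. Outside $O(m)$ points, $\phi(x)\e(hx/p)$ is the trace function of a lisse sheaf of weight zero and of rank at most $C^m$, all of whose breaks are $O(1)$. By hypothesis and semisimplicity, this sheaf has no geometric coinvariants, so its $H^2_c$ vanishes. The Euler--Poincar\'e formula~\cite[Chapter~2]{Katz} gives $\dim H^1_c\le C^m$ after enlarging $C$, and Deligne's theorem~\cite{Del} yields
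$$
\left|\sum_{x\in\F_p}\phi(x)\e(hx/p)\right|\le C^mp^{1/2},\qquad h\in\F_p.
$$
These bounds are preserved by an affine change of variable, so we may assume that $\cC$ is an interval.

The complete periods contribute at most $C^mXp^{-1/2}$. What remains is an interval with $M\le\min\{p,X\}$ terms. Convolving its indicator function with the uniform probability measure on $\{1,\ldots,H\}$ changes the sum by $O(C^mH)$. By the Cauchy inequality and Parseval's identity, the absolute values of the Fourier coefficients of the convolution have sum at most $(M/H)^{1/2}$. Taking $H=\lceil(pM)^{1/3}\rceil$, we see that this interval contributes $O(C^m(pX)^{1/3})$. Since $p\le X^2U^{-2}$, the lemma follows.
\end{proof}

The next two lemmas say that a representation has few affine symmetries. The first is a geometric form of an argument from~\cite[Section~6]{FKM1}.

\begin{lemma}\label{lem:stab}
Let $V$ be an irreducible representation of bounded conductor. Suppose that $\gamma^*V\cong V$, where the slope of $\gamma$ has large order. Then $V$ is one-dimensional, tame, and unramified outside $\infty$ and the fixed point of $\gamma$.
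\end{lemma}

\begin{proof}
After a translation we have $\gamma(x)=\alpha x$, where $\alpha$ has order $n$. The ramified points other than $0$ and $\infty$ form orbits of size $n$, so there are none. The covering $x\mapsto x^n$ is cyclic, with Galois group generated by $\gamma$. Since $V$ is irreducible and invariant, it is a pull-back under this covering. The covering is tame and totally ramified at $0$ and $\infty$, so the Swan conductors of $V$ at these points are multiples of $n$, see~\cite[Section~1.13]{Katz}. Hence they vanish, and $V$ factors through the tame fundamental group of $\mathbb G_m$, which is abelian.
\end{proof}

\begin{lemma}\label{lem:local}
Let $V$ be an irreducible representation of bounded conductor, and let $s$ be a finite point at which inertia does not act on $V$ by multiplication by a tame character. If $\gamma(s)=s$ and the slope of $\gamma$ has large order, then $V\otimes\gamma^*V^\vee$ has no nonzero $\Pi_s$-invariants.
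\end{lemma}

\begin{proof}
Suppose the contrary. Then the restrictions of $V$ and $\gamma^*V$ to $\Pi_s$ have a common constituent. By Clifford's theorem each restriction is a multiple of the sum of one $\Pi$-orbit of irreducible representations. As the dimensions are equal, the two restrictions are isomorphic.

Let $\cA\subseteq\End V$ be the image of the group algebra of $\Pi_s$, on which $\Pi$ acts by conjugation. Since $\gamma$ fixes $s$, the corresponding algebra for $\gamma^*V$ is $\gamma^*\cA$. Both are quotients of the group algebra by the same ideal, so $\gamma^*\cA\cong\cA$ as representations of $\Pi$. Each irreducible constituent of $\cA$ is therefore fixed by some $\gamma^j$ with $1\le j\le(\dim V)^2$. By Lemma~\ref{lem:stab} and semisimplicity, $\Pi$ acts on $\cA$ through the tame fundamental group of $\mathbb A^1\setminus\{s\}$. An inertia group at $s$ maps onto this group, and the wild inertia lies in the kernel.

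Let $I\subseteq\cA$ be the image of that inertia group. The image of the wild inertia is central in $I$ and the quotient is procyclic, so $I$ is abelian. Every element of $\Pi$ acts on $\cA$ as some element of $I$ does, and hence centralises $I$. By Schur's lemma, inertia acts on $V$ by a character $\vartheta$. The isomorphism of the two restrictions gives $\gamma^*\vartheta=\vartheta$. As in the proof of Lemma~\ref{lem:stab}, the Swan conductor of $\vartheta$ is then a multiple of the order of $\gamma$. So $\vartheta$ is tame, contrary to the hypothesis.
\end{proof}

We now divide the non-exceptional functions into three types.

\begin{lemma}\label{lem:types}
If $\cK$ is not exceptional and $p$ is large enough, then, after renumbering the forms, at least one of the following holds.
\begin{enumerate}
\item[(I)] The Zariski closure $G$ of the image of $\Pi$ in ${\rm GL}(W)$ has a non-abelian Lie algebra.
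\item[(II)] $W$ is ramified at a finite point $s$ which is not a zero of any $L_i$.
\item[(III)] At the zero $s$ of $L_1$, inertia does not act on $W$ by multiplication by a tame character.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that all three fail for every numbering, and let $\overline G$ be the image of $G$ in ${\rm PGL}(W)$. The map $\Pi\to\overline G$ is unramified at all finite points. The affine line has no nontrivial tame \'etale coverings, so $\overline G$ has no nontrivial finite quotient of order prime to $p$.

The group $G$ is reductive, so its identity component is a torus. The weight spaces of this torus are permuted transitively by $\overline G$. For $p>\dim W$ this action is trivial, so the torus consists of scalars and $\overline G$ is finite. By Jordan's theorem $\overline G$ has a normal abelian subgroup of bounded index. For large $p$ it follows that $\overline G$ is abelian, and hence is a $p$-group.

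Commutators in $G$ are now scalars of determinant one. They define a bimultiplicative map from $\overline G\times\overline G$ to the roots of unity of order dividing $\dim W$, and such a map is trivial. So $G$ is abelian and $\dim W=1$. As (II) and (III) fail, $\cK$ is exceptional.
\end{proof}

From now on we fix one of the three cases that holds, together with the point $s$ in cases (II) and (III).

\section{Integers with a prescribed number of small prime divisors}

This section and the next are common to both theorems. Fix a small $\eta\in(0,1/10)$.
\begin{itemize}
\item For Theorem~\ref{thm:all} we put $\nu=\nu_1=\cdots=\nu_k=1$, $E=1$ and $Z=(\log\log U)^{1-2\eta}$.
\item For Theorem~\ref{thm:two} we may assume that $\eps\le1/2$, and we put $U=p^\eps$ and $Z=(\log p)^{1/2-\eta}$. We let $E$ be a sufficiently large fixed power of $\log N$.
\end{itemize}
In both cases we may assume that $U$ is large, and we have
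\begin{equation}\label{eq:E}
\sum_{m\le T}\tau_{\nu_i}(m)^4\le ET\quad(0<T\le N^2),\qquad
\sum_{n\le N}\prod_{i=1}^k\tau_{\nu_i}(L_i(n))^2\ll EN.
\end{equation}
Choose a constant $A$ with $Z^A\ge EZ^{2\nu+2}$, and put
$$
y=Z^A,\quad z=\exp Z,\quad R=\lceil Z^\eta\rceil,\quad Y=z^R,\quad J=\lceil(\log Z)^2\rceil.
$$
We also define the constants
$$
r=\lceil2A/\eta\rceil,\qquad r_1=r,\qquad r_2=\cdots=r_k=4r.
$$
Then
\begin{equation}\label{eq:par}
R^{r/2}\ge y\ge EZ^{2\nu+2},\qquad\log Y\le2Z^{1+\eta},\qquad Y=U^{o(1)}.
\end{equation}
The letter $\ell$ always denotes a prime. Let $\cP_0$ be the set of primes in $(y,z]$, so that
$$
\cL=\sum_{\ell\in\cP_0}\frac1\ell=\log Z-\log\log Z+O(1).
$$

We need one auxiliary form. Suppose that we are in case (II) and that $s=-b_0/a_0$ in $\overline\F_p$ for some coprime integers with $1\le a_0\le Y$ and $|b_0|\le Y$. Then we put $L_0(n)=a_0n+b_0$; this form is not proportional to any of $L_1,\ldots,L_k$. In every other situation we put $L_0(n)=1$.

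We call an integer $n$ {\it regular\/} if
\begin{itemize}
\item the product $L_0(n)\cdots L_k(n)$ is divisible by at most $J$ primes from $\cP_0$, and by the square of none of them;
\item each of $L_1(n),\ldots,L_k(n)$ is divisible by at least $4r$ primes from $\cP_0$.
\end{itemize}

We recall the following special case of the bound of Nair and Tenenbaum~\cite{NT}, see also~\cite{Hen}.

\begin{lemma}\label{lem:NT}
Uniformly for multiplicative functions $0\le F_i\le\tau_{\nu_i}$,
$$
\sum_{n\le N}\prod_{i=1}^kF_i(L_i(n))\ll
N\exp\left(\sum_{\ell\le N}\frac{F_1(\ell)+\cdots+F_k(\ell)-k}{\ell}\right).
$$
\end{lemma}

\begin{lemma}\label{lem:irreg}
The integers which are not regular contribute
$$
O\left(N(\log N)^{\nu_1+\cdots+\nu_k-k}Z^{-\nu(1-2\eta)}\right)
$$
to $\sC_p(\cK,N)$.
\end{lemma}

\begin{proof}
There are $O(N/y)$ integers $n\le N$ with $\ell^2\mid L_i(n)$ for some $i$ and some $\ell\in\cP_0$. A prime which divides two of the numbers $L_i(n)$ divides one of the nonzero integers $a_ib_j-a_jb_i=O(Y)$. There are $O(\log Y)$ such primes, and those in $\cP_0$ account for $O(NZ^2/y)$ values of $n$. Since $z^J\le N$, the number of $n\le N$ for which $L_0(n)\cdots L_k(n)$ has more than $J$ prime divisors in $\cP_0$ is at most
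$$
2N\frac{((k+1)\cL)^J}{J!}\ll\frac Ny.
$$
By the Cauchy inequality, \eqref{eq:E} and~\eqref{eq:par}, the integers violating the first condition therefore contribute $O(NZ^{-\nu})$.

Let $\omega(m)$ count the primes of $\cP_0$ dividing $m$. If $\omega(L_i(n))<4r$, then $\eta^{\omega(L_i(n))}\gg1$. We apply Lemma~\ref{lem:NT} with $F_i=\tau_{\nu_i}\eta^{\omega}$ and $F_j=\tau_{\nu_j}$ for $j\ne i$. This saves the factor $\exp(-\nu_i(1-\eta)\cL)\ll Z^{-\nu(1-2\eta)}$, as required.
\end{proof}

For $\cP\subseteq\cP_0$, we say that $n$ is {\it adapted\/} to $\cP$ if it is regular, if $L_0(n)$ has no prime divisor in $\cP$, and if $L_i(n)$ has exactly $r_i$ prime divisors in $\cP$ for $i=1,\ldots,k$. Choose $\cP$ at random, including each prime of $\cP_0$ independently with probability $1/J$. A regular $n$ is then adapted to $\cP$ with probability
$$
\rho(n)\ge J^{-4kr}(1-1/J)^J=Z^{o(1)}.
$$
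For a given $\cP$ we put
$$
w(n)=\frac1{Z\rho(n)}\prod_{i=1}^k\ \prod_{\ell\in\cP,\ \ell\mid L_i(n)}f_i(\ell)
$$
if $n$ is adapted to $\cP$, and $w(n)=0$ otherwise. Then $|w(n)|\le1$. Moreover, $w(n)$ depends only on which of $L_0(n),\ldots,L_k(n)$ are divisible by $\ell$ and by $\ell^2$, for $\ell\in\cP_0$.

Let $m^\flat$ be the largest divisor of $m$ with no prime factor in $\cP$, and put $g_i(m)=f_i(m^\flat)$. The contribution of the regular integers to $\sC_p(\cK,N)$ is exactly the expectation of $Z\Sigma$, where
$$
\Sigma=\sum_{n\le N}w(n)\cK(n)\prod_{i=1}^kg_i(L_i(n)).
$$
We shall prove that, uniformly in $\cP$,
\begin{equation}\label{eq:goal}
\Sigma\ll NEZR^{-r/2}.
\end{equation}
By~\eqref{eq:par} this gives $Z\Sigma\ll NZ^{-\nu}$. Together with Lemma~\ref{lem:irreg}, it implies both theorems on taking $\eta$ small enough.

We now fix $\cP$, which we may assume to be non-empty. Let $\sigma_m$ be the sum of the reciprocals of all integers which are products of $m$ primes from $\cP$, repetitions being allowed.

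\begin{lemma}\label{lem:D}
There are an integer $D\le Y$ and a non-empty set $\cD\subseteq[D,2D)$ of products of $R$ primes from $\cP$ such that
$$
\sigma_{R+r_i}\ll\frac{\#\cD}{D}Z^2R^{-r_i},\qquad i=1,\ldots,k.
$$
\end{lemma}

\begin{proof}
A dyadic decomposition gives $D$ and $\cD$ with $\sigma_R\ll D^{-1}\#\cD\log Y$. Put $P_j=\sum_{\ell\in\cP}\ell^{-j}$, so that $P_{j+1}\le P_j/y$. Newton's identity $m\sigma_m=\sum_{j=1}^mP_j\sigma_{m-j}$ shows that
$$
(m+1)\sigma_{m+1}=P_1\sigma_m+\sum_{j=1}^mP_{j+1}\sigma_{m-j}\le(\cL+m/y)\sigma_m.
$$
Since $R+4r\le y$, we get $\sigma_{R+r_i}\le(\cL+1)^{r_i}R^{-r_i}\sigma_R$. Finally, $(\cL+1)^{r_i}\log Y\ll Z^2$.
\end{proof}

\section{Averaging over dilations}

An {\it edge\/} is a pair of integers $e=(d,j)$ with $d\in\cD$ and $0\le j<D$. Its {\it vertices\/} are the numbers
$$
v_i(e)=a_ij+b_id,\qquad i=1,\ldots,k.
$$
We put
$$
\gamma_e(x)=\frac{x+j}{d},\qquad W_e=\gamma_e^*W,\qquad\cK_e(x)=\cK(\gamma_e(x)),
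$$
where in the last two expressions $\gamma_e$ is reduced modulo $p$. For an integer $x$ we set $w_e(x)=w(n)$ if $n=(x+j)/d$ is an integer in $[1,N]$, and $w_e(x)=0$ otherwise. We say that $e$ is {\it active\/} at $x$ if $w_e(x)\ne0$.

Sums over $x$ run over $-D<x\le2DN$ unless stated otherwise, and we write
$$
X=3DN,\qquad M=DN\#\cD.
$$
If $n=(x+j)/d$, then $dL_i(n)=a_ix+v_i(e)$. As $g_i(dm)=g_i(m)$, we have the identity
\begin{equation}\label{eq:lift}
\frac MN\,\Sigma=\sum_x\sum_{e\ \text{active}}w_e(x)\cK_e(x)\prod_{i=1}^kg_i(a_ix+v_i(e)).
\end{equation}

At a given $x$, there is at most one active edge for each $d$. If $e$ is active, then $a_ix+v_i(e)$ is a multiple of $d$ with exactly $R+r_i$ prime factors in $\cP$, counted with multiplicity. Therefore, for every $v$,
\begin{equation}\label{eq:deg}
\#\{e\ \text{active}:\ v_i(e)=v\}\le\binom{R+r_i}{r_i}\ll R^{r_i}.
\end{equation}
Define
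$$
S_i(x)=\sum_v\tau_{\nu_i}\bigl((a_ix+v)^\flat\bigr)^2,
$$
where $v$ runs over the distinct values of $v_i(e)$ on the active edges. Each integer is of the form $a_ix+v$ in $O(D)$ ways. By~\eqref{eq:E} and Lemma~\ref{lem:D},
\begin{equation}\label{eq:few}
\sum_xS_i(x)\ll D\cdot DNE\sigma_{R+r_i}\ll MEZ^2R^{-r_i}.
\end{equation}
This is the sense in which there are far fewer vertices than edges.

Next we record which edges can interfere with one another.
\begin{itemize}
\item In case (I) we write $e\prec e'$ if $\End W_e$ and $\End W_{e'}$ have a common irreducible constituent of dimension greater than one.
\item In cases (II) and (III) we put $\xi_e=\gamma_e^{-1}(s)=ds-j$, and write $e\prec e'$ if $W_{e'}$ is ramified at $\xi_e$.
\end{itemize}
A {\it link\/} is an ordered pair of edges $t=(e,e')$ with $v_1(e)=v_1(e')$, such that $e\not\prec e'$ in cases (I) and (II), and $e\ne e'$ in case (III). It is active if both of its edges are. We put
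$$
W_t=W_e\otimes W_{e'}^\vee,\qquad\cK_t=\cK_e\overline{\cK_{e'}},\qquad w_t=w_e\overline{w_{e'}}.
$$
For links $t=(e,e')$ and $\tilde t=(\tilde e,\tilde e')$ we write $t\prec\tilde t$ if $e\prec\tilde e$ or $e\prec\tilde e'$.

\begin{lemma}\label{lem:links}
The following hold for every $x$.
\begin{enumerate}
\item[(a)] Each active edge belongs to $O(1)$ pairs $(e,e')$ of active edges which satisfy $v_1(e)=v_1(e')$ but are not links.
\item[(b)] For each link $\tilde t$ there are at most $B$ active links $t$ with $t\prec\tilde t$, where $1\le B\ll R^{2r}$.
\end{enumerate}
Furthermore,
\begin{enumerate}
\item[(c)] if $t_1,\ldots,t_m$ are links and $\bigotimes_iW_{t_i}^\pm$ is degenerate, then for every $i$ there is $i'\ne i$ with $t_i\prec t_{i'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d\ne d'$ lie in $\cD$ and $(d/d')^n=1$ in $\F_p$, then $p\le|d^n-d'^n|\le Y^n$. By~\eqref{eq:par}, the ratio $d/d'$ thus has large order. In proving (c) we suppose that $t_1=(e,e')$ satisfies $t_1\not\prec t_i$ for all $i>1$, and show that the product is not degenerate.

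{\it Case\/} (I). Fix an edge $\tilde e$ and irreducible constituents $V$, $V'$ of $\End W$ with $\dim V>1$. By Lemma~\ref{lem:stab}, all edges $e$ with $\gamma_e^*V\cong\gamma_{\tilde e}^*V'$ have the same $d$. Hence $O(1)$ active edges satisfy $e\prec\tilde e$. The relation is symmetric, so (a) follows, and (b) follows from~\eqref{eq:deg}.

For (c), let $\bG$ be the Zariski closure of the image of $\Pi$ acting on the direct sum of the representations attached to all $2m$ edges. It is reductive, and its Lie algebra $\mathfrak g$ has non-abelian image in $\End W_e$. So some minimal $\bG$-stable ideal $\mathfrak s$ of $[\mathfrak g,\mathfrak g]$ acts nontrivially on $W_e$. This ideal is an irreducible representation of $\Pi$ of dimension at least three, and it embeds in $\End W_e$. If it acted nontrivially on one of the other summands $W_{\tilde e}$, it would also embed in $\End W_{\tilde e}$, giving $e\prec\tilde e$. This is excluded, both for $\tilde e=e'$ and for the edges of the other links.

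The $\mathfrak s$-invariants of $W_e^\pm$ form a proper $\bG$-stable subspace, and so vanish. Thus the tensor product has no nonzero $\mathfrak s$-invariants. Since $\mathfrak s$ is semisimple, the product has no one-dimensional subrepresentation.

{\it Case\/} (II). We claim that distinct active edges $e=(d,j)$ and $e'=(d',j')$ have $\xi_e\ne\xi_{e'}$. Indeed, $d\ne d'$, and equality would give $s=(j-j')/(d-d')$. Then $L_0(n)=a_0n+b_0$, and
$$
a_0(j-j')+b_0(d-d')\equiv0\pmod p.
$$
The left side is at most $2Y^2<p$ in absolute value, so it is zero. This means that
$$
d\,L_0\left(\frac{x+j}{d}\right)=d'L_0\left(\frac{x+j'}{d'}\right).
$$
Neither value of $L_0$ has a prime divisor in $\cP$, so $d=d'$, a contradiction. As each $W_{\tilde e}$ has $O(1)$ ramified points, the claim and~\eqref{eq:deg} give (b).

Let $s_1$ be the zero of $L_1$. If $v_1(e)=v_1(e')$ and $e\prec e'$, then $ds_1-j=d's_1-j'$ and $ds-j=d's'-j'$ for some ramified point $s'$ of $W$. Hence $d(s-s_1)=d'(s'-s_1)$. Since $s\ne s_1$, the ratio $d/d'$ takes $O(1)$ values modulo $p$, which proves (a).

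For (c), the factor $W_e^\pm$ is the only one ramified at $\xi_e$. So the product has no nonzero $\Pi_{\xi_e}$-invariants.

{\it Case\/} (III). Here (a) is trivial. The point $\xi_e=-v_1(e)/a_1$ determines $v_1(e)$, because $0\le v_1(e)<p$. By~\eqref{eq:deg}, for a given $\tilde e$ there are $O(R^r)$ active edges $e\prec\tilde e$, and each is the first edge of $O(R^r)$ active links. This proves (b).

For (c), the edges of $t_1$ have $\xi_e=\xi_{e'}$ and $d\ne d'$. The map $\gamma=\gamma_e^{-1}\gamma_{e'}$ fixes $\xi_e$, has slope $d/d'$, and satisfies $\gamma^*W_e=W_{e'}$. By Lemma~\ref{lem:local} and semisimplicity, neither $W_{t_1}$ nor its dual has nonzero $\Pi_{\xi_e}$-invariants. All the other factors are unramified at $\xi_e$, so the same is true of the product.
\end{proof}

We now group the terms of~\eqref{eq:lift} according to $x$ and $v_1(e)$, and remove $g_1$ by the Cauchy inequality. By Lemma~\ref{lem:links}(a) and~\eqref{eq:E}, the pairs of edges which are not links contribute $O(ME)$ to the resulting sum of squares. Using~\eqref{eq:few} with $i=1$, we obtain
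$$
\left|\frac MN\,\Sigma\right|^2\ll MEZ^2R^{-r}\left(ME+\sum_x|T(x)|\right),
$$
where
$$
T(x)=\sum_{t=(e,e')}w_t(x)\cK_t(x)\prod_{i=2}^kg_i(a_ix+v_i(e))\,\overline{g_i(a_ix+v_i(e'))}
$$
and the sum is over the active links. So~\eqref{eq:goal} is a consequence of the estimate
\begin{equation}\label{eq:T}
\sum_x|T(x)|\ll ME,
\end{equation}
which we prove separately for the two theorems.

\section{Proof of Theorem~\ref{thm:all}}

Here $E=1$ and $|g_i|\le1$. By~\eqref{eq:par} we have $\log Y\le2(\log\log U)^{1-\eta}$, and so
\begin{equation}\label{eq:tiny}
\exp(Y^2)=U^{o(1)}.
\end{equation}

We cut the range of $x$ into $O(Y^2)$ intervals, on each of which every condition $1\le(x+j)/d\le N$ either always holds or always fails. We then split these intervals into residue classes modulo
$$
\prod_{\ell\le z}\ell^{R+2}\le4^{z(R+2)}\le\exp(Y^2).
$$
This gives $U^{o(1)}$ progressions, with difference prime to $p$, on each of which all the weights $w_e(x)$ are constant. Since $T(x)\ll Y^2$, the progressions with fewer than $XU^{-1/3}$ terms contribute $O(X)$ to~\eqref{eq:T}, which is admissible.

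Let $\cC$ be one of the other progressions and let $\cT$ be the set of links which are active on it. We may assume that $\cT$ is not empty. By~\eqref{eq:deg},
$$
\#\cT\ll R^r\#\cD,
$$
and trivially $\#\cT\le Y^2$. The number
$$
q=S_2(x)+\cdots+S_k(x),\qquad x\in\cC,
$$
counts the pairs $(i,v)$ with $i\ge2$ such that $v=v_i(e)$ for an active edge $e$. It does not depend on $x\in\cC$, and $1\le q\le kY$.

Attach two variables $\alpha_{i,v}$ and $\beta_{i,v}$ to each such pair, and consider
$$
T(x;\alpha,\beta)=\sum_{t=(e,e')\in\cT}w_t(x)\cK_t(x)\prod_{i=2}^k\alpha_{i,v_i(e)}\beta_{i,v_i(e')}.
$$
This is an affine function of each of its $2q$ variables, and $T(x)$ is its value at a point with all coordinates in the unit disc. The disc lies in the square with corners $\pm1\pm\sqrt{-1}$. By convexity,
$$
|T(x)|^{2q}\le\sum_{\alpha,\beta}|T(x;\alpha,\beta)|^{2q},
$$
where the sum is over the $4^{2q}$ ways of placing every variable at a corner. The functions $g_i$ have now disappeared. Expanding the right side and applying Lemma~\ref{lem:Del}, we obtain
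\begin{equation}\label{eq:mom}
\sum_{x\in\cC}|T(x)|^{2q}\le C^q\left(\Delta\,\#\cC+(\#\cT)^{2q}XU^{-2/3}\right),
\end{equation}
where $C$ is a constant and $\Delta$ is the number of $(t_1,\ldots,t_{2q})\in\cT^{2q}$ for which the corresponding tensor product is degenerate.

By Lemma~\ref{lem:links}(c), for each such tuple there is a map $\phi$ from $\{1,\ldots,2q\}$ to itself, without fixed points, such that $t_i\prec t_{\phi(i)}$ for all $i$. This map has at most $q$ cycles. Mark one index in each cycle. The links at the marked indices can be chosen in at most $\#\cT$ ways each. For any other index there are at most $2q$ choices of $\phi(i)$, and, once $t_{\phi(i)}$ is known, at most $B$ choices of $t_i$. Therefore
$$
\Delta\le\sum_{m=1}^q\binom{2q}{m}(\#\cT)^m(2qB)^{2q-m}.
$$
If $2qB\le\#\cT$ this gives
$$
\Delta\le(8qB\,\#\cT)^q,
$$
and otherwise the same bound follows from $\Delta\le(\#\cT)^{2q}$.

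By~\eqref{eq:tiny} we have $(\#\cT)^{2q}\le U^{1/3}$, so the second term inside the brackets in~\eqref{eq:mom} is at most $\#\cC$. The H\"older inequality now gives
$$
\sum_{x\in\cC}|T(x)|\ll\#\cC\,(qB\,\#\cT)^{1/2}
\ll(R^{3r}\#\cD)^{1/2}\sum_{x\in\cC}\left(\sum_{i=2}^kS_i(x)\right)^{1/2}.
$$
We sum over $\cC$ and use the Cauchy inequality and~\eqref{eq:few}. Since $r_i=4r$ for $i\ge2$, we find that
$$
\sum_x|T(x)|\ll X+(R^{3r}X\#\cD)^{1/2}(MZ^2R^{-4r})^{1/2}\ll M+MZR^{-r/2}\ll M.
$$
This proves~\eqref{eq:T}, and hence the theorem.\qed

\begin{proof}[Proof of Corollary~\ref{cor:ST}]
The Kloosterman sheaf of rank two has geometric monodromy group ${\rm SL}_2$. Its only finite singularity is at $0$, where inertia acts through nontrivial unipotent matrices, see~\cite[Chapters~4 and~11]{Katz}. Consider the direct sum of its shifts by $1,\ldots,k$. The normal subgroup generated by inertia at $-i$ acts only on the $i$th summand, and has Zariski closure ${\rm SL}_2$. So the monodromy group of the sum is ${\rm SL}_2^k$.

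Consequently, for non-negative integers $m_1,\ldots,m_k$ which are not all zero, the function
$$
\prod_{i=1}^k\frac{\sin((m_i+1)\theta_p(n+i))}{\sin\theta_p(n+i)}
$$
agrees, up to sign and apart from $k$ residues, with the trace function of a geometrically irreducible sheaf of rank at least two and of bounded conductor. The indicator function of $f(n)=\delta_i$ is a linear combination of the multiplicative functions $1$, $f$ and $f^2$. By Theorem~\ref{thm:all}, the sum of the displayed function over $\cA$ is $o(N)$. The result follows from Weyl's criterion for the measure $\mu_{\rm ST}^{\otimes k}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}

For $k=2$ the sum $T(x)$ is a bilinear form, which allows us to use a moment of much lower order. Define a square matrix of size $O(D)$ by
$$
\bA_x(v,v')=\sum_{\substack{t=(e,e')\\ v_2(e)=v,\ v_2(e')=v'}}w_t(x)\cK_t(x).
$$
In terms of its operator norm we have
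\begin{equation}\label{eq:norm}
|T(x)|\le\|\bA_x\|\,S_2(x).
\end{equation}
Put
$$
q=\lceil3\log Y\rceil,\qquad H=q\lceil(\log\log p)^2\rceil.
$$
Since $Z=(\log p)^{1/2-\eta}$, we have
\begin{equation}\label{eq:size}
q\log Y+H\log z\ll Z^{2+2\eta}=o(\log p).
\end{equation}

We start from the inequality
\begin{equation}\label{eq:trace}
\|\bA_x\|^{2q}\le\tr(\bA_x\bA_x^*)^q=\sum_{(t_1,\ldots,t_{2q})}\ \prod_{i=1}^{2q}\bigl(w_{t_i}(x)\cK_{t_i}(x)\bigr)^\pm.
\end{equation}
The signs alternate, and the sum is over {\it chains\/}, that is, cyclic sequences of links in which consecutive links lie alternately in the same column and in the same row of the matrix. The $4q$ edges of a chain form a cyclic sequence in which consecutive edges share a vertex. We keep only those chains in which, for any two consecutive edges, $d'$ is obtained from $d$ by replacing at most $4r$ prime factors. The other chains are never active, since two active edges with a common vertex have $d$ and $d'$ dividing an integer with at most $R+4r$ prime factors in $\cP$. We call a chain degenerate if $\bigotimes_iW_{t_i}^\pm$ is.

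\subsection*{Degenerate chains}
Fix $x$. By~\eqref{eq:deg}, each row and each column contains $O(R^{5r})$ active links. For a degenerate chain, Lemma~\ref{lem:links}(c) gives indices $\phi(i)\ne i$ with $t_i\prec t_{\phi(i)}$. Either $\phi(i)<i$ for some $q$ indices, or $\phi(i)>i$ for some $q$ indices. Accordingly, we build the chain in increasing or in decreasing order, starting from one of the $O(D)$ rows. There are at most $4^q$ ways to select these $q$ indices. At each of them there are at most $2qB$ choices for the link, and at each of the other indices there are $O(R^{5r})$ choices. So the degenerate chains contribute at most
\begin{equation}\label{eq:degen}
Y(CqR^{7r})^q
\end{equation}
to~\eqref{eq:trace}, for some constant $C$.

\subsection*{Non-degenerate chains}
We show that these contribute $O(X)$ after summation over $x$. Fix such a chain, and let $Q\le Y^{4q}$ be the least common multiple of the numbers $d$ which occur in it. Its weight vanishes unless $x$ lies in a certain interval and
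\begin{equation}\label{eq:cong}
d\mid x+j\quad\text{for every edge $(d,j)$ of the chain}.
\end{equation}
We may assume that~\eqref{eq:cong} is soluble, in which case it defines one class modulo $Q$. We split this class into $Q^2$ classes modulo $Q^3$ and fix one of them. On the interval, the weight equals
$$
\Phi(x)=\prod_{(d,j)}w\left(\frac{x+j}{d}\right)^{\pm},
$$
the product being over the $4q$ edges.

For $\ell\mid Q$, all the numbers $(x+j)/d$ are now fixed modulo $\ell^2$. For $\ell\in\cP_0$ with $\ell\nmid Q$, we call a congruence $x\equiv c\pmod{\ell^2}$ an {\it event\/} if it makes one of the numbers $L_i((x+j)/d)$, $i=0,1,2$, divisible by $\ell$. There are at most $12q\ell$ events for each $\ell$, and events with the same $\ell$ exclude one another. The value $\Phi(x)$ depends only on the set $\cE(x)$ of events which hold at $x$. Assigning the value zero to sets which do not occur, we obtain by M\"obius inversion
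$$
\Phi(x)=\sum_{\cE\subseteq\cE(x)}c(\cE),\qquad|c(\cE)|\le2^{\#\cE}.
$$

We truncate this sum to $\#\cE<H$. Put $m=\#\cE(x)$. For $m<H$ there is no error. For $m\ge H$ we use $\binom mh\le\binom mH\binom Hh$ to bound the error by
$$
1+\sum_{h<H}2^h\binom mh\le3^H\binom mH.
$$

Each of the at most $z^{3H}$ retained sets $\cE$ restricts $x$ to a progression with difference prime to $p$, to which Lemma~\ref{lem:Del} applies. There are at most $Y^{8q}$ chains, and at most $Y^{8q}$ classes for each of them. Since $U=p^\eps$, it follows from~\eqref{eq:size} that the retained terms contribute in total at most
$$
Y^{16q}(2z^3)^HC^qXU^{-2/3}\ll X.
$$

We turn to the errors. By~\eqref{eq:size} we have $Q^3z^{2H}\le X$. Hence, summing over $x$ in one class modulo $Q^3$,
$$
3^H\sum_x\binom{\#\cE(x)}{H}\le\frac{2X}{Q^3}\cdot\frac{(36q\cL)^H}{H!}\le\frac{2X}{Q^3}\exp(-H).
$$
The error for one chain is therefore at most $C^q\exp(-H)X/Q$. Moreover, $X/Q$ is at most twice the number of solutions $x\in[1,X]$ of~\eqref{eq:cong}.

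It remains to count the chains which satisfy~\eqref{eq:cong} for a given $x\in[1,X]$. In such a chain each $j$ is determined by the corresponding $d$, so there are at most $Y$ choices for the first edge. Each subsequent edge $(d',j')$ shares a vertex $v$ with its predecessor $(d,j)$. Then both $d$ and $d'$ divide the positive integer $a_ix+v\le p^{O(1)}$, which has $O(\log p)$ prime factors. As $d'$ arises from $d$ by replacing at most $4r$ of them, there are $(\log p)^{O(1)}$ choices for $d'$. Altogether the errors contribute at most
$$
XY(\log p)^{O(q)}\exp(-H)\ll X.
$$

\subsection*{Conclusion}
Combining these bounds with~\eqref{eq:trace} and~\eqref{eq:degen}, we get
$$
\sum_x\|\bA_x\|^{2q}\le XY(\Lambda/3)^{2q}
$$
for some $\Lambda\ll ZR^{7r/2}$. Also $\sum_xS_2(x)^2\ll D^2XE$, by the Cauchy inequality and~\eqref{eq:E}. Since $\|\bA_x\|\le\Lambda+\Lambda^{1-q}\|\bA_x\|^q$, we deduce from~\eqref{eq:norm} and~\eqref{eq:few} that
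\begin{align*}
\sum_x|T(x)|&\ll\Lambda\sum_xS_2(x)+\Lambda3^{-q}(XY)^{1/2}(D^2XE)^{1/2}\\
&\ll MEZ^3R^{-r/2}+\Lambda XE^{1/2}Y^{-3/2}.
\end{align*}
By~\eqref{eq:par}, and because $\Lambda=Z^{O(1)}$, both terms are $O(ME)$. This proves~\eqref{eq:T}, and hence the theorem.\qed

\section{Comments}

Some functions of the shape~\eqref{eq:exc} have to be excluded. The characters $\chi_i$ can be cancelled by the $f_i$, and the phase $\e(n/p)$ hardly varies for $n=o(p)$. One still expects cancellation when the polynomial $P(n)/p$ is far from the major arcs, but our method does not give it, because the dilates of a polynomial phase satisfy too many relations. In particular, we prove nothing about the untwisted Chowla conjecture.

No power saving is possible in the generality of our theorems. Take $L_1(n)=n$, $f_2=\cdots=f_k=1$ and $\cK(n)=\e(n^{-1}/p)$, with $N<p$. Let $f_1(\ell)=\overline{\cK(\ell)}$ for the primes $\ell\in(N/2,N]$, and let $f_1$ vanish at all other prime powers. Then $|\sC_p(\cK,N)|\gg N/\log N$.

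The double logarithm in Theorem~\ref{thm:all} arises because the order of the moment in~\eqref{eq:mom} is the number of vertices, while Lemma~\ref{lem:Del} is useful only for $O(\log p)$ factors. For $k=2$, a moment whose order is the logarithm of the size of the matrix is enough. It would be interesting to save a power of $\log p$ for $k\ge3$ as well, and to treat products of three or more divisor functions.

\begin{thebibliography}{99}

\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler,
`Disjointness of M\"obius from horocycle flows',
{\it From Fourier Analysis and Number Theory to Radon Transforms and Geometry\/}, Devel. Math., {\bf 28}, Springer, New York, 2013, 67--83.

\bibitem{Cho} S. Chowla,
{\it The Riemann hypothesis and Hilbert's tenth problem\/}, Gordon and Breach, New York, 1965.

\bibitem{Del} P. Deligne,
`La conjecture de Weil, II',
{\it Publ. Math. IH\'ES\/}, {\bf 52} (1980), 137--252.

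\bibitem{Ell} P. D. T. A. Elliott,
`On the correlation of multiplicative and the sum of additive arithmetic functions',
{\it Mem. Amer. Math. Soc.\/}, {\bf 112} (1994), no.~538.

\bibitem{Erd} P. Erd\H{o}s,
`Note on sequences of integers no one of which is divisible by any other',
{\it J. London Math. Soc.\/}, {\bf 10} (1935), 126--128.

\bibitem{FKM1} \'E. Fouvry, E. Kowalski and P. Michel,
`Algebraic trace functions over the primes',
{\it Duke Math. J.\/}, {\bf 163} (2014), 1683--1736.

\bibitem{FKM2} \'E. Fouvry, E. Kowalski and P. Michel,
`A study in sums of products',
{\it Phil. Trans. R. Soc., Ser. A\/}, {\bf 373} (2015), 20140309.

\bibitem{Fra} N. Frantzikinakis,
`Good weights for the Erd\H{o}s discrepancy problem',
{\it Discrete Analysis\/}, 2020 (available from \url{http://arxiv.org/abs/1903.01881}).

\bibitem{FH} N. Frantzikinakis and B. Host,
`Furstenberg systems of bounded multiplicative functions and applications',
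{\it Intern. Math. Res. Notices\/}, {\bf 2021} (2021), 6077--6107.

\bibitem{GM} L. Grimmelt and J. Merikoski,
`Twisted correlations of the divisor function via discrete averages of ${\rm SL}_2(\mathbb R)$ Poincar\'e series',
{\it Preprint\/}, 2024.

\bibitem{HR} H. A. Helfgott and M. Radziwi{\l}{\l},
`Expansion, divisibility and parity',
{\it Preprint\/}, 2021 (available from \url{http://arxiv.org/abs/2103.06853}).

\bibitem{Hen} K. Henriot,
`Nair--Tenenbaum bounds uniform with respect to the discriminant',
{\it Math. Proc. Cambridge Philos. Soc.\/}, {\bf 152} (2012), 405--424; erratum, {\bf 157} (2014), 375--377.

\bibitem{Hug} S. D. Hughes,
`Two-point Chowla and multiplicative functions at shifted primes',
{\it Preprint\/}, 2026 (available from \url{http://arxiv.org/abs/2612.15815}).

\bibitem{Kat} I. K\'atai,
`A remark on a theorem of H. Daboussi',
{\it Acta Math. Hungar.\/}, {\bf 47} (1986), 223--225.

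\bibitem{Katz} N. M. Katz,
{\it Gauss sums, Kloosterman sums, and monodromy groups\/}, Ann. of Math. Studies, {\bf 116}, Princeton Univ. Press, 1988.

\bibitem{KS} M. A. Korolev and I. E. Shparlinski,
`Sums of algebraic trace functions twisted by arithmetic functions',
{\it Pacific J. Math.\/}, {\bf 304} (2020), 505--522.

\bibitem{Lic} J. D. Lichtman,
`Improved bounds for the binary Chowla conjecture',
{\it Preprint\/}, 2026 (available from \url{http://arxiv.org/abs/2611.28392}).

\bibitem{NT} M. Nair and G. Tenenbaum,
`Short sums of certain arithmetic functions',
{\it Acta Math.\/}, {\bf 180} (1998), 119--144.

\bibitem{OAI} OpenAI,
`Ordinary two-point correlations of multiplicative functions',
{\it Preprint\/}, 2026 (available from \url{https://github.com/openai/math}).

\bibitem{Pil} C. Pilatte,
`Improved bounds for the two-point logarithmic Chowla conjecture',
{\it Preprint\/}, 2023 (available from \url{http://arxiv.org/abs/2310.19357}).

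\bibitem{Sar} P. Sarnak,
`M\"obius randomness and dynamics',
{\it Not. South Afr. Math. Soc.\/}, {\bf 43} (2012), 89--97.

\bibitem{Tao} T. Tao,
`The logarithmically averaged Chowla and Elliott conjectures for two-point correlations',
{\it Forum Math. Pi\/}, {\bf 4} (2016), e8.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen,
`Odd order cases of the logarithmically averaged Chowla conjecture',
{\it J. Th\'eor. Nombres Bordeaux\/}, {\bf 30} (2018), 997--1015.

\bibitem{Wal} M. N. Walsh,
`Shifted convolutions of divisor functions',
{\it Preprint\/}, 2026 (available from \url{http://arxiv.org/abs/2610.40439}).

\end{thebibliography}
\end{document}
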